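\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Gh}{\widehat{\Gamma}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Li}{\operatorname{Li}}
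\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Gromov-Witten invariants from functions on arc spaces]{Gromov-Witten invariants of Calabi-Yau manifolds from functions on arc spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a polarized Calabi-Yau manifold we attach the ring of regular functions on the space of formal arcs in its punctured cone, and we compare the growth of this ring with the quantum central charge of the structure sheaf. For every Calabi-Yau manifold, the leading term is given by the Gamma class, with an exponentially small error controlled by the least degree of a rational curve. On a threefold, the corrections are given by the genus-zero Gromov-Witten invariants, multiple covers included, up to the first degree in which the rational curves fail to be smooth, infinitesimally rigid and disjoint. In that range the invariants can be read off from dimensions of spaces of functions, with no equations, mirror map or virtual class. An analogue holds in every dimension.
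\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Landau-Ginzburg/Calabi-Yau correspondence identifies two curve-counting theories as expansions of a single system of periods. It was proved in genus zero by Chiodo and Ruan for the quintic threefold \cite{CR} and by Clader for the complete intersections $X_{3,3}$ and $X_{2,2,2,2}$ \cite{Clader}; see \cite{CIR} and \cite{ClR} for weighted versions. Proofs in all genera for the quintic have recently appeared in \cite{GJR} and \cite{CCF}. Each of these results starts from equations for the variety, whose weights and degrees determine the periods through a product of Gamma functions. An arbitrary Calabi-Yau manifold comes with no such presentation.

We look here for a source of the periods that is intrinsic to the manifold. The source we propose is a Hilbert series, that of the ring of regular functions on the space of arcs in the punctured cone over the manifold. Its coefficients are dimensions of spaces of global sections. If they are replaced by Euler characteristics, a scaling limit of the series gives the Gamma class. Our main point is that the difference between the dimensions and the Euler characteristics gives the instanton corrections.

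This picture has several ancestors. Givental derived $J$-functions heuristically from spaces of loops and discs \cite{Gi1}, and the Gamma class has a similar heuristic origin \cite{GLO} \cite{GGI}. The closest rigorous result that we know is due to Braverman and Finkelberg \cite{BF}. They treat flag varieties, where the characters of sections on arc spaces are $q$-Whittaker functions, by means of representation theory. Hilbert series of arc spaces of singularities were studied in \cite{BMS}. In the theory of hyperbolicity, functions on jet spaces are known as jet differentials. They have been counted to leading order on varieties of general type \cite{GG} \cite{Demailly} \cite{Merker}, and the local contribution of a node of a surface to symmetric differentials was exploited in \cite{BdO}, following \cite{Wahl}. We know of no earlier paper in which the number of such sections on a compact Calabi-Yau manifold is expressed through Gromov-Witten invariants.

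\subsection{Main result}

Let $X$ be a smooth complex projective variety of dimension $n$ with $K_X\cong\O_X$. Let $L$ be an ample line bundle and put $H=c_1(L)$. Let $C$ be the complement of the zero section in $L^{-1}$; when $L$ is very ample, this is the affine cone over $X$ with its vertex removed. The space $J_\infty C$ of arcs $\operatorname{Spec}\C[[\tau]]\to C$ carries two actions of $\C^*$, one scaling the fibers of $C$ and one scaling $\tau$. They give a bigrading
\[\O(J_\infty C)=\bigoplus_{l,m}\mathcal{R}_{l,m}\]
by \emph{degree} $l$ and \emph{weight} $m$, with finite-dimensional pieces. Write $(x;q)_\infty=\prod_{j\ge0}(1-xq^j)$. For $t>0$ and $l\ge1$, set
\begin{equation}\label{V}
V_l(t)=\Big(\frac tl\Big)^{n}\,(q;q)_\infty^{\,n+1}\sum_{m\ge0}\dim\mathcal{R}_{l,m}\;q^m,\qquad q=e^{-t/l}.
\end{equation}

On the Gromov-Witten side, let $\Gh_X=\prod_i\Gamma(1+x_i)$, where the $x_i$ are the Chern roots of $T_X$. For $s>0$, put
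\[Z_s(t)=\int_X e^{tH}\,\Gh_X\Bigg(1+\sum_{0<H\cdot\beta\le s}e^{-tH\cdot\beta}\,\ev_*\frac{[\M_{0,1}(X,\beta)]^{\vir}}{1+\psi}\Bigg).\]
This pairs the Gamma class with the small $J$-function at $z=-1$. Up to normalization, it is the quantum central charge of $\O_X$ \cite{Hosono} \cite{Iritani}, truncated in degree $s$. For a threefold,
\[Z_s(t)=\frac{t^3}{6}H^3-\zeta(2)\,t\,c_2\!\cdot\! H-\zeta(3)\,c_3+\sum_{0<d\le s}N_d\,(2+dt)\,e^{-dt},\]
where $N_d$ is the genus-zero invariant of degree $d$.

\begin{definition}\label{system}
An \emph{exceptional system} in $X$ is a finite, possibly empty, disjoint union $R=\bigsqcup_\nu R_\nu$ of subvarieties of the following kind. Each $R_\nu$ is a projective space $\P^{N-1}$ with $N\ge2$, and it has an analytic neighborhood isomorphic to a neighborhood of the zero section in
\[Y=\operatorname{Tot}\big(\O_{\P^{N-1}}(-d_1)\oplus\cdots\oplus\O_{\P^{N-1}}(-d_r)\big),\qquad d_i\ge1.\]
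The integers $N,r,d_i$ may depend on $\nu$. We write $L|_{R_\nu}=\O(e_\nu)$, and we let $\delta(R)\le\infty$ be the infimum of the degrees of the rational curves in $X$ that do not lie in $R$.
\end{definition}

Adjunction gives $\sum d_i=N$ and $n=N+r-1$. To each component we attach the Mellin-Barnes integral
\begin{equation}\label{Phi}
\Phi_\nu(u)=\frac1{2\pi i}\int_{\operatorname{Re}w=-1/2}e^{uw}\,\Gamma(w)^N\prod_{i=1}^r\Gamma(-d_iw)\,dw .
\end{equation}

\begin{theorem}\label{main}
Let $R$ be an exceptional system in $X$, and let $0<s<\delta(R)$. There is a constant $A$ such that, for all $t>0$,
\[\limsup_{l\to\infty}\Big|V_l(t)-\int_Xe^{tH}\,\Gh_X-\sum_\nu\Phi_\nu(e_\nu t)\Big|\le Ae^{-st}.\]
\end{theorem}

The case $R=\emptyset$ applies to every Calabi-Yau manifold. It says that the Gamma class governs the growth of the ring up to the degree of the first rational curve. The terms $\Phi_\nu$ have the following meaning.

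\begin{corollary}\label{GW}
Suppose that every component of $R$ has codimension at least two, and let $0<s<\delta(R)$. Then
\begin{equation}\label{corr}
\limsup_{l\to\infty}|V_l(t)-Z_s(t)|=O(e^{-st})\qquad\text{as }t\to\infty.
\end{equation}
In particular, let $X$ be a threefold whose rational curves of degree at most $D\in\Z_{\ge0}$ are smooth and disjoint, with normal bundle $\O(-1)^{\oplus2}$. Then \eqref{corr} holds for all $s<D+1$, and the numbers $\dim\mathcal{R}_{l,m}$ determine $N_1,\dots,N_D$.
\end{corollary}

We expect \eqref{corr} to hold for every $s$ whenever $X$ contains no uniruled divisor, but we do not prove this. Our method stops at the first rational curve that cannot be placed in an exceptional system. On a general quintic this happens in degree five, because of nodal plane curves. We also do not show that $V_l(t)$ itself converges. Some hypothesis on divisors is necessary; see Remark \ref{divisor}.

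\subsection{Organization of the paper}

Section \ref{background} expresses $\mathcal{R}_{l,m}$ as the space of sections of a vector bundle, and describes this bundle near $R$. Section \ref{euler} computes the Euler characteristic of its pushforward to the space obtained by contracting $R$; this produces the main terms of Theorem \ref{main}. It remains to show that the higher cohomology of the pushforward is small. Section \ref{sections} supplies the geometric input, which is that there are many functions of large weight wherever there are no rational curves of small degree. Section \ref{proof} turns this into a vanishing theorem and completes the proofs.

\subsection{Acknowledgments}

The question arose from reading \cite{Clader}. The filtration of Lemma \ref{filtration} is that of Green and Griffiths \cite{GG}. The probabilistic treatment of high derivatives follows an idea of Demailly \cite{Demailly}, and the use of Schur functors to bound cohomology follows Merker \cite{Merker}. Local Euler characteristics are used as in \cite{Wahl} and \cite{BdO}.

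\section{Arc spaces and exceptional systems}\label{background}

\subsection{Jets of the punctured cone}

Let $J_kC$ be the space of maps $\operatorname{Spec}\C[\tau]/\tau^{k+1}\to C$. The pushforward of its structure sheaf to $X$ is
\[\bigoplus_{l\in\Z}\bigoplus_{m\ge0}E_{k,m}\otimes L^l,\]
where $E_{k,m}$ is the vector bundle of functions of degree $0$ and weight $m$. This bundle does not depend on $k$ once $k\ge m$, and we then call it $E_m$. Thus
\[\mathcal{R}_{l,m}=H^0(X,E_m\otimes L^l).\]
The bundle $W=E_1$ of invariant one-forms on $C$ is an extension
\[0\to\Omega_X\to W\to\O_X\to0.\]
It has rank $\rho=n+1$ and trivial determinant.

\begin{lemma}\label{filtration}
Fix $k\ge0$. The bundle $E_m$ has a filtration whose quotients are
\[E_{k,m_0}\otimes\bigotimes_{j>k}\Sym^{a_j}W,\]
one for each solution of $m_0+\sum_{j>k}ja_j=m$ in nonnegative integers. Likewise, $E_{k,m_0}$ has a filtration with quotients $\bigotimes_{j\le k}\Sym^{a_j}W$, where $\sum_{j\le k} ja_j=m_0$.
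\end{lemma}

\begin{proof}
Choose local coordinates $z_i$ on $C$ that are homogeneous for the fiber action, and let $z_{i,j}$ be the coefficient of $\tau^j$ in $z_i$. Under a change of coordinates, the $z_{i,j}$ with $j\ge1$ fixed transform like the $dz_i$, up to polynomials in coefficients of smaller order. To a monomial attach the sequence $(a_j)_{j>k}$, where $a_j$ counts its factors of order $j$. Order these sequences by the last entry in which they differ. The span of the monomials whose sequence is at most a given one is independent of the coordinates, and the quotients are as stated. The second assertion is proved in the same way.
\end{proof}

In particular, $\sum_m\rk(E_m)q^m=(q;q)_\infty^{-\rho}$. From now on we write
\[\epsilon=t/l,\qquad q=e^{-\epsilon},\qquad\langle c_m\rangle=\epsilon^n(q;q)_\infty^\rho\sum_{m\ge0}c_mq^m,\]
so that $V_l(t)=\langle h^0(E_m\otimes L^l)\rangle$. The convergence of this series will follow from Lemma \ref{crude}. We will also use the function
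\[\Gamma_q(y)=(1-q)^{1-y}\frac{(q;q)_\infty}{(q^y;q)_\infty},\]
which tends to $\Gamma(y)$ as $q\to1$, locally uniformly on $\operatorname{Re}y>0$ \cite{GR}.

\subsubsection{Schur bundles}

Because $\det W$ is trivial, every dominant weight $\lambda=(\lambda_1\ge\cdots\ge\lambda_\rho)$ of $SL_\rho$ defines a bundle $S_\lambda W$. Put $\|\lambda\|=\lambda_1-\lambda_\rho$; then $\lambda$ is a sum of $\|\lambda\|$ fundamental weights. The sum $\bigoplus_\lambda S_\lambda W$ is an algebra under the Cartan product, generated by the exterior powers of $W$. We fix an integer $c\ge1$ such that
\begin{equation}\label{c}
\textstyle\bigwedge^iW\otimes L^c\ \ (0<i<\rho)\quad\text{and}\quad I_R\otimes L^c\quad\text{are globally generated.}
\end{equation}

\subsection{The local model}\label{local}

Fix a component of $R$ and drop the index $\nu$. The variety $Y$ is the quotient of $(\C^N\setminus0)\times\C^r$ by $\C^*$, where the coordinates $x_1,\dots,x_N$ have degree $1$ and $y_i$ has degree $-d_i$. The affinization of $Y$ contracts the zero section to a point and is an isomorphism elsewhere. Gluing these contractions, we get a proper map
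\[\phi:X\to\Xb\]
to a compact complex space. We pass freely between algebraic and analytic coherent sheaves by GAGA.

For $x\in\Z$ and $i\ge1$, the group $H^i(Y,\O(x))$ vanishes unless $i=N-1$. The dimension of $H^{N-1}(Y,\O(x))$ is the number of $(\alpha,\beta)\in\Z_{>0}^N\times\Z_{\ge0}^r$ with $\sum\alpha_i+\sum d_i\beta_i=-x$. Writing $x_-=\max(-x,0)$, we therefore have
\begin{equation}\label{count}
h^{N-1}(Y,\O(x))=\frac{x_-^n}{n!\,d_1\cdots d_r}+O\big((1+|x|)^{n-1}\big).
\end{equation}

The higher direct images of $\O_X$ vanish. By the exponential sequence, $L\cong\O(e)$ on a small neighborhood $U$ of the component. Over $U$, the cone $C$ is thus the quotient of $(\C^N\setminus0)\times\C^r$ by the free action of $\mu_e$. Let $x_{i,j}$ and $y_{i,j}$ be the Taylor coefficients of the coordinates. Then
\begin{equation}\label{split}
(E_m\otimes L^l)|_U=\bigoplus_\mu\O(el-\deg\mu)\cdot\mu,
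\end{equation}
where $\mu$ runs over the monomials of weight $m$ in the $x_{i,j}$ and $y_{i,j}$ with $j\ge1$. Consequently, \emph{the filtration of Lemma \ref{filtration} splits near $R$}. This is our reason for taking arcs in $C$ rather than in $X$.

\subsubsection{The defect}

For a vector bundle $\F$ on $X$ and $i\ge1$, let $\ell^i(\F)$ be the length of $R^i\phi_*\F$. Define the \emph{defect}
\[b(\F)=\sum_{i\ge1}h^i(\Xb,\phi_*\F).\]
Since the higher direct images have finite support, the Leray spectral sequence gives
\begin{equation}\label{leray}
\Big|h^0(\F)-\chi(\F)+\sum_{i\ge1}(-1)^i\ell^i(\F)\Big|\;\le\; b(\F)\;\le\;\sum_{i\ge1}\big(h^i(\F)+\ell^i(\F)\big).
\end{equation}

\subsubsection{Cases of interest}\label{interest}

A smooth rational curve in a threefold with normal bundle $\O(-1)^{\oplus2}$ contracts to an ordinary double point, and so it has the standard neighborhood \cite[\S5]{Reid}. Finitely many disjoint curves of this kind form an exceptional system, with $N=2$ and $d_1=d_2=1$.

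Let $X\subset\P^{p+3}$ be a general Calabi-Yau complete intersection of $p$ hypersurfaces, so that the degrees add up to $p+4$. Lines in $\P^{p+3}$ depend on $2p+4$ parameters, and each imposes $2p+4$ linear conditions on the equations. By generic smoothness, the scheme of lines on $X$ is finite and reduced, so each line has normal bundle $\O(-1)^{\oplus2}$. Pairs of incident lines depend on $3p+7$ parameters and impose $3p+8$ conditions, so the lines on $X$ are disjoint. Corollary \ref{GW} therefore applies with $D=1$ to a general $X_{3,3}$ or $X_{2,2,2,2}$.

On a general quintic, all rational curves of degree at most $4$ are smooth with normal bundle $\O(-1)^{\oplus2}$, and there is no connected, reduced, reducible curve of degree at most $9$ with rational components \cite{JK}. There the corollary applies with $D=4$.

\section{The Euler characteristic}\label{euler}

\subsection{The global term}

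\begin{proposition}\label{RR}
For every $t>0$,
\[\lim_{l\to\infty}\langle\chi(E_m\otimes L^l)\rangle=\int_Xe^{tH}\,\Gh_X.\]
\end{proposition}

\begin{proof}
The Chern roots of $W$ are $0,-x_1,\dots,-x_n$. By Lemma \ref{filtration},
\[(q;q)_\infty^\rho\sum_mq^m\ch(E_m)=\prod_{i=1}^n\frac{(q;q)_\infty}{(qe^{-x_i};q)_\infty}.\]
Apply Riemann-Roch, and absorb the factor $\epsilon^n$ by multiplying $H$ and each $x_i$ by $\epsilon$. The result is
\[\langle\chi(E_m\otimes L^l)\rangle=\int_Xe^{tH}\prod_{i=1}^n\frac{\epsilon x_i}{1-e^{-\epsilon x_i}}\,(1-q)^{x_i}\,\Gamma_q(1+x_i).\]
The factors $(1-q)^{x_i}$ multiply to $1$, because $c_1(X)=0$. Now let $\epsilon\to0$.
\end{proof}

\subsection{The local terms}

\begin{proposition}\label{localterm}
For $i\ge1$, a component $R_\nu\cong\P^{N-1}$ contributes to $\ell^i(E_m\otimes L^l)$ only when $i=N-1$. If $\ell_{\nu,m}$ is this contribution, then for every $t>0$,
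\[\lim_{l\to\infty}(-1)^N\langle\ell_{\nu,m}\rangle=\Phi_\nu(e_\nu t).\]
\end{proposition}

\begin{proof}
The first claim follows from \eqref{split}. For the second, give each monomial $\mu$ of weight $m$ the probability $(q;q)_\infty^\rho q^m$. Let $M_i$ be the number of its factors of the form $x_{i,j}$, and $M_i'$ the number of the form $y_{i,j}$. These $\rho$ random variables are independent, and each satisfies
\[\EE\,q^{wM}=\frac{(q;q)_\infty}{(q^{1+w};q)_\infty}=(1-q)^w\,\Gamma_q(1+w),\qquad\operatorname{Re}w>-1.\]
Put $x=el-\sum M_i+\sum d_iM_i'$. By \eqref{split},
\[\langle\ell_{\nu,m}\rangle=\epsilon^n\,\EE\,h^{N-1}(Y,\O(x)).\]
Since $\sum d_i=N$, the powers of $1-q$ cancel in the moment generating function of $\epsilon x$:
\[\EE\,e^{w\epsilon x}=e^{etw}\,\Gamma_q(1+w)^N\prod_i\Gamma_q(1-d_iw),\qquad-1<\operatorname{Re}w<1/N.\]
As $l\to\infty$, this converges on the strip to the same expression with $\Gamma$ in place of $\Gamma_q$. Hence $\epsilon x$ converges in law to a random variable $\Xi$ with that generating function, and all powers of $|\epsilon x|$ are uniformly integrable. By \eqref{count},
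\[\lim_{l\to\infty}\langle\ell_{\nu,m}\rangle=\frac{\EE\,\Xi_-^n}{n!\,d_1\cdots d_r}.\]
Insert the formula
\[\frac{\Xi_-^n}{n!}=\frac1{2\pi i}\int_{\operatorname{Re}w=-1/2}\frac{e^{w\Xi}}{(-w)^{n+1}}\,dw,\]
and exchange the integral with the expectation, as absolute convergence permits. Since $n+1=N+r$, the relations $\Gamma(1+w)=w\Gamma(w)$ and $\Gamma(1-d_iw)=-d_iw\,\Gamma(-d_iw)$ turn the result into $(-1)^N\Phi_\nu(et)$.
\end{proof}

\section{Functions of large slope}\label{sections}

The \emph{slope} of a section of $E_{k,m}\otimes L^a$, with $a>0$, is the ratio $m/a$. We view such a section as a function on $J_kC$. The aim of this section is the following statement.

\subsection{Statement}

\begin{proposition}\label{free}
Let $0<s<\delta(R)$. For every sufficiently large $k$, there are $m,a>0$ with $m/a>s$ such that the sections of $E_{k,m}\otimes L^a$ have no common zero among the nonconstant jets in $J_kC$ centered over $X\setminus R$.
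\end{proposition}

Explicit determinants take care of the jets that move in $X$ at low order. The remaining jets are handled by a positivity argument.

\subsection{Pad\'e determinants}

\begin{lemma}\label{pade}
Let $0<s<\delta(R)$ and $k'\ge1$. For every sufficiently large $k$, there are finitely many functions on $J_kC$ of slope greater than $s$ with the following property. They have no common zero among the jets whose image in $X$ is centered outside $R$ and is nonconstant modulo $\tau^{k'+1}$.
\end{lemma}

\begin{proof}
Choose $b$ such that $L^b$ is very ample. Two sections $f_0,f_1$ of $L^b$ are functions on $C$, and they restrict along an arc $\gamma$ to power series $\xi_0,\xi_1$. For $p,p'\ge1$, let $D_{p,p'}(\gamma)$ be the determinant, in the monomial bases, of
\[\C[\tau]_{<p}\oplus\C[\tau]_{<p'}\to\C[\tau]/\tau^{p+p'},\qquad(g_1,g_0)\mapsto g_1\xi_1+g_0\xi_0 .\]
This is a function on $J_\infty C$ of degree $b(p+p')$ and weight $\binom{p+p'}2-\binom p2-\binom{p'}2=pp'$. Multiplying $\xi_0$ and $\xi_1$ by a common unit does not change whether it vanishes.

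Let $\gamma$ be an arc whose image in $X$ is nonconstant and centered outside $R$. We claim that some $D_{p,p'}$ of slope greater than $s$ is nonzero at $\gamma$. Choose $f_0$ nonzero at the center of $\gamma$. There are two cases.

Suppose first that, for some $f_1$, the series $\xi_1/\xi_0=\sum u_j\tau^j$ is not a rational function. Then $D_{p,p}(\gamma)$ is a nonzero multiple of $\det(u_{i+j+1})_{0\le i,j<p}$. By Kronecker's criterion \cite[Ch.~I]{Salem}, a series is rational if these Hankel determinants vanish for all large $p$. So $D_{p,p}(\gamma)\ne0$ for arbitrarily large $p$, and the slope of $D_{p,p}$ is $p/2b$.

Otherwise, the image of $\gamma$ is the germ at $0$ of a nonconstant map $\P^1\to X$. Its image is a rational curve not contained in $R$, so its degree $p$ with respect to $L^b$ is at least $b\,\delta(R)$. Choose $f_0,f_1$ general. Up to a common unit, $\xi_0$ and $\xi_1$ are then coprime polynomials of degree $p$. Let $p'\ge p$, and let $(g_1,g_0)$ lie in the kernel of the map above. The polynomial $g_1\xi_1+g_0\xi_0$ has degree less than $p+p'$, so it is zero. Hence $\xi_0$ divides $g_1$, which forces $g_1=g_0=0$. Thus $D_{p,p'}(\gamma)\ne0$. As $p'\to\infty$, the slope $pp'/b(p+p')$ tends to $p/b>s$. This proves the claim.

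The arcs whose image is centered outside $R$ and nonconstant modulo $\tau^{k'+1}$ form an open subscheme of $J_\infty C$. It is a finite union of spectra of countably generated $\C$-algebras. The Nullstellensatz holds for such algebras, because $\C$ is uncountable. By the claim, finitely many determinants of slope greater than $s$ therefore have no common zero on this subscheme. They are functions on $J_kC$ for all large $k$, and every $k$-jet extends to an arc.
\end{proof}

\subsection{The remaining jets}

\begin{proof}[Proof of Proposition \ref{free}]
Choose a rational number $s_1$ with $s<s_1<\delta(R)$, and an integer $j_0\ge2cs_1$. Put $k'=(n+1)j_0$. Let $k\ge k'$ be large enough for Lemma \ref{pade}, applied to $s_1$ and $k'$. Let
\[\pi:P=\operatorname{Proj}_X\bigoplus_mE_{k,m}\to X.\]
This is a bundle of weighted projective spaces, so $P$ is normal. Its points are the nonconstant jets modulo the two scaling actions. When $k!$ divides $m$, the sheaf $\O(m)$ is a relatively ample line bundle, and $\pi_*\O(m)=E_{k,m}$. Let $T\subset P$ be the closed set of jets whose image in $X$ is constant modulo $\tau^{k'+1}$.

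Raise the functions of Lemma \ref{pade} to suitable powers, and multiply them by sections of powers of $L$. We obtain global sections of a single line bundle
\[\mathcal{D}=\O(m)\otimes\pi^*L^a,\qquad m=s_1a,\quad k!\mid m,\]
whose common zeros lie in $T\cup\pi^{-1}(R)$.

Over the neighborhood $U$ of a component of $R$, the bundle $\mathcal D$ also has the local sections
\begin{equation}\label{locsec}
x_{i,j}^{m/j}\,x_{i',0}^{\,ea-m/j}\qquad\text{and}\qquad y_{i,j}^{m/j}\,x_{i',0}^{\,ea+d_im/j},\qquad j_0\le j\le k.
\end{equation}
The exponents are nonnegative because $j_0\ge s_1$. Let $\mathfrak b$ be the ideal on $\pi^{-1}(U)$ generated by \eqref{locsec} together with the global sections above.

\subsubsection*{Step 1}
\emph{Along any curve germ in $T\cap\pi^{-1}(U)$ that is not contained in $\pi^{-1}(R)$, we have}
\begin{equation}\label{order}
\ord\mathfrak b\le\frac m{j_0}\ord I_R.
\end{equation}

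After a ramified base change, the germ lifts to a family of nonconstant jets $(x(\tau),y(\tau))$ in $(\C^N\setminus0)\times\C^r$. Since the germ lies in $T$,
\[x(\tau)\equiv g(\tau)\,x(0),\qquad y_i(\tau)\equiv g(\tau)^{-d_i}\,y_i(0)\pmod{\tau^{k'+1}},\]
where $g(0)=1$ and the coefficients of $g$ are regular on the germ. Let $\bar g$ be the value of $g$ at the closed point.

If some $x_{i,j}$ or $y_{i,j}$ with $j\ge j_0$ is nonzero at the closed point, then $\ord\mathfrak b=0$. Otherwise $\bar g$ is a polynomial of degree less than $j_0$, and it is nonconstant because the jet is. Choose $i$ with $\ord y_{i,0}=\ord I_R$.

Suppose that $\bar g^{-d_i}$ were congruent modulo $\tau^{k'+1}$ to a polynomial $h$ of degree less than $j_0$. Since $d_i\le n$, the polynomial $\bar g^{d_i}h$ would have degree at most $k'$. It would then equal $1$, which is impossible. So for some $j_0\le j\le k'$, the coefficient of $\tau^j$ in $g^{-d_i}$ is a unit. For this $j$ we have $\ord y_{i,j}=\ord I_R$, and \eqref{order} follows.

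Applied to constant germs, \eqref{order} shows that $\mathfrak b$ has no zero on $T\setminus\pi^{-1}(R)$. The global sections show that it has no zero outside $T\cup\pi^{-1}(R)$. Hence $\mathfrak b$ is trivial away from $\pi^{-1}(R)$, and it extends to an ideal on $P$ with this property. Let $\widetilde P$ be its blowup, and put
\[\mathcal N=\mathcal D\otimes\mathfrak b\,\O_{\widetilde P}.\]

\subsubsection*{Step 2}
\emph{The line bundle $\mathcal N$ is nef.}

Let $B$ be a smooth projective curve mapping to $\widetilde P$. If $B$ lies over $R$, then $\mathcal N|_B$ is generated by the sections that define $\mathfrak b$. If $B$ lies neither over $R$ nor over $T$, then one of the global sections gives a nonzero section of $\mathcal N|_B$. In both cases the degree is nonnegative.

Suppose that $B$ lies over $T$ but not over $R$. We first show that
\begin{equation}\label{degree}
\deg\O(m)|_B\ge-\frac{cm}{j_0}\,L\cdot B.
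\end{equation}
A jet $\gamma$ in $T$ has the form $\gamma(\tau)\equiv g(\tau)\cdot\gamma(0)$ modulo $\tau^{k'+1}$, with $g=1+\sum g_j\tau^j$. Each $g_j$ is a function of degree $0$ and weight $j$ on the cone over $T$. If some $g_j$ does not vanish identically on $B$, then $g_j^{m/j}$ is a nonzero section of $\O(m)|_B$.

Otherwise, let $j>k'$ be the first order at which the general jet of $B$ is nonconstant. On jets that are constant modulo $\tau^j$, the $j$th coefficient is a tangent vector to $C$. By \eqref{c}, it pairs nontrivially with some section of $W\otimes L^c$. The $(m/j)$th power of this pairing is a nonzero section of $\O(m)\otimes L^{cm/j}$ on $B$. This proves \eqref{degree}.

By \eqref{c} again, the total order of vanishing of $I_R$ on $B$ is at most $c\,L\cdot B$. Combining this with \eqref{order} and \eqref{degree},
\[\deg\mathcal N|_B\ge\Big(a-\frac{2cm}{j_0}\Big)L\cdot B\ge0.\]

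\subsubsection*{Step 3}
Choose $m',a'>0$ such that $\mathcal A=\O(m')\otimes\pi^*L^{a'}\otimes\mathfrak b\,\O_{\widetilde P}$ is ample. Then $\mathcal N^p\otimes\mathcal A$ is ample for every $p\ge0$. For large $p$, we have $(pm+m')/(pa+a')>s$. A high power of $\mathcal N^p\otimes\mathcal A$ is globally generated. Since $P$ is normal, its sections descend to sections on $P$ of this slope, and they have no common zero outside $\pi^{-1}(R)$.
\end{proof}

\section{Proof of the correspondence}\label{proof}

Fix $0<s<\delta(R)$. Fix also an integer $k>2\rho cs$ for which Proposition \ref{free} holds. This is possible because $c$ does not depend on $k$. Constants in this section may depend on $X$, $L$, $R$, $s$ and $k$, but not on $t$ or $l$.

After tensoring with $L^l$, the quotients in Lemma \ref{filtration} are direct sums of the bundles
\[\F_{m_0,\lambda}=E_{k,m_0}\otimes S_\lambda W\otimes L^l.\]
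The filtration splits near $R$, and $\phi$ is an isomorphism elsewhere. So $\phi_*$ is exact on the filtration, and
\begin{equation}\label{subadd}
b(E_m\otimes L^l)\le\sum b(\F_{m_0,\lambda}),
\end{equation}
where the sum runs over all these summands, with multiplicity.

\subsection{A vanishing theorem}

\begin{lemma}\label{serre}
Let $S$ be a polynomial ring in finitely many variables, multigraded with finite-dimensional pieces. Let $\G=\bigoplus\G_\alpha$ be a finitely generated graded $\O_X\otimes S$-module. There is an $l_0$ such that
\[H^i(X,\G_\alpha\otimes L^p)=0\qquad\text{and}\qquad R^i\phi_*(\G_\alpha\otimes L^p)=0\]
for all $\alpha$, all $i\ge1$ and all $p\ge l_0$.
\end{lemma}

\begin{proof}
Resolve $\G$ on the left by finite sums of shifted copies of $L^{-p_j}\otimes S$, for $j=0,1,\dots$. Choose $l_0$ so that both vanishing statements hold for $L^{p-p_j}$ whenever $p\ge l_0$ and $j\le n$. Both functors vanish in degrees above $n$, so the claim follows by dimension shifting in each graded piece.
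\end{proof}

By \eqref{c}, the algebra $\mathcal B=\bigoplus_\lambda S_\lambda W\otimes L^{c\|\lambda\|}$ is generated over $\O_X$ by finitely many homogeneous global sections. Lemma \ref{serre} therefore applies to it.

\begin{proposition}\label{vanishing}
There is an $l_0$ such that $b(\F_{m_0,\lambda})=0$ whenever
\[l\ge m_0/s+c\|\lambda\|+l_0.\]
\end{proposition}

\begin{proof}
Let $m$ and $a$ be as in Proposition \ref{free}. Then
\[\mathcal E=\bigoplus_{m_0\ge0}E_{k,m_0}\otimes L^{a\lfloor m_0/m\rfloor}\]
is a graded module over $\Sym H^0(E_{k,m}\otimes L^a)$. Over $X\setminus R$, these sections vanish simultaneously only on constant jets. So the ideal they generate there contains $E_{k,m_0}$ for all $m_0$ greater than some $m_1$. Let $\mathcal E'\subset\mathcal E$ be the submodule generated by the pieces with $m_0\le m_1$. It is finitely generated, and it equals $\mathcal E$ over $X\setminus R$.

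Apply Lemma \ref{serre} to $\mathcal E'\otimes\mathcal B$. If $l$ satisfies the stated inequality, then $p=l-a\lfloor m_0/m\rfloor-c\|\lambda\|$ is at least $l_0$. So
\[\G=\mathcal E'_{m_0}\otimes\mathcal B_\lambda\otimes L^p\]
is a subsheaf of $\F_{m_0,\lambda}$ that has no higher cohomology and no higher direct images. Hence $\phi_*\G$ has no higher cohomology on $\Xb$. The sheaves $\G$ and $\F_{m_0,\lambda}$ agree outside $R$, so $\phi_*\F_{m_0,\lambda}/\phi_*\G$ has finite support. It follows that $\phi_*\F_{m_0,\lambda}$ has no higher cohomology either.
\end{proof}

For the other summands, a rough bound is enough.

\begin{lemma}\label{crude}
There is a constant $A$ such that, for $l\ge1$, the defect $b(\F_{m_0,\lambda})$ and all the numbers $h^i(\F_{m_0,\lambda})$ are at most
\[A\,\rk(\F_{m_0,\lambda})\,(l+m_0+\|\lambda\|)^n.\]
\end{lemma}

\begin{proof}
Put $v=l+m_0+\|\lambda\|$. Near $R$, the bundle $W$ is a sum of line bundles whose degrees add up to zero. So $\F_{m_0,\lambda}$ is a sum of line bundles $\O(x)$ there, with $|x|=O(v)$. By \eqref{count}, the numbers $\ell^i$ satisfy the stated bound. By \eqref{leray}, it remains to bound the $h^i$.

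By Lemma \ref{filtration}, it suffices to treat $\F=S_\mu W\otimes L^l$ with $\|\mu\|\le m_0+\|\lambda\|$. Lemma \ref{serre}, applied to $\mathcal B$, gives $p=O(v)$ such that $L^p$ is very ample and $\F\otimes L^{jp}$ has no higher cohomology for any $j\ge1$. Take $n+1$ sections of $L^p$ with no common zero. Their Koszul complex is a right resolution of $\F$ by sums of the bundles $\F\otimes L^{jp}$ with $1\le j\le n+1$. Therefore
\[\sum_ih^i(\F)\le\sum_{j=1}^{n+1}\binom{n+1}j\chi(\F\otimes L^{jp}).\]
Each Chern root of $\F\otimes L^{jp}$ is a combination of $H$ and the Chern roots of $W$ with coefficients $O(v)$. By Riemann-Roch, the right side is $O(\rk(\F)\,v^n)$.
\end{proof}

\subsection{Distribution of the summands}

For every $m$, give each summand $\F_{m_0,\lambda}$ in \eqref{subadd} the probability $(q;q)_\infty^\rho\,q^m\rk(\F_{m_0,\lambda})$. This defines a probability measure, and by Lemma \ref{filtration} the random variables
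\[\xi=\epsilon m_0,\qquad\eta=\epsilon\|\lambda\|\]
are independent.

\begin{lemma}\label{tails}
For $0<\theta<1$ and all $q\in(0,1)$,
\[\EE\,e^{\theta\xi}\le(1-\theta)^{-k\rho},\qquad\EE\,e^{k\eta/2\rho}\le4^{k+1}\rho^2.\]
\end{lemma}

\begin{proof}
The first expectation equals $\prod_{j\le k}\big((1-q^j)/(1-q^{(1-\theta)j})\big)^\rho$. Each ratio is at most $(1-\theta)^{-1}$, by the concavity of $1-e^{-x}$.

For the second, let $h=\operatorname{diag}(1,0,\dots,0,-1)\in\mathfrak{sl}_\rho$. Let $\kappa(\lambda)$ be the trace of $e^{k\epsilon h}$ on $S_\lambda$, divided by $\dim S_\lambda$. The character of $\bigotimes_{j>k}\Sym(\C^\rho)$ gives
\begin{equation}\label{character}
\EE\,\kappa(\lambda)=\prod_{j>k}\frac{(1-q^j)^2}{(1-q^{j-k})(1-q^{j+k})}=\prod_{j=1}^k\frac{1-q^{j+k}}{1-q^j}\le\binom{2k}k\le4^k.
\end{equation}

We now bound $\kappa(\lambda)$ from below. The eigenvalues of $h$ on $S_\lambda$ are symmetric about $0$, and they have absolute value at most $\|\lambda\|$. Their mean square is $2\operatorname{Cas}(\lambda)/(\rho^2-1)$, where $\operatorname{Cas}(\lambda)$ is the eigenvalue of the Casimir element of the trace form. Since $\operatorname{Cas}(\lambda)\ge(\lambda,\lambda)\ge\|\lambda\|^2/2$, the mean square is at least $\|\lambda\|^2/\rho^2$. So a proportion of at least $3/(4\rho^2)$ of the eigenvalues have absolute value at least $\|\lambda\|/2\rho$. By symmetry,
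\[\kappa(\lambda)\ge\frac1{4\rho^2}\,e^{k\eta/2\rho}.\]
Together with \eqref{character}, this proves the lemma.
\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $t>0$, and let $l$ be so large that $\epsilon l_0\le1$. By Proposition \ref{vanishing}, a summand can have nonzero defect only if
\[\xi+cs\,\eta>s(t-1).\]
For $0<\theta<1$, the indicator function of this event is at most $e^{\theta(\xi+cs\eta-s(t-1))}$. By \eqref{subadd} and Lemma \ref{crude},
\[\langle b(E_m\otimes L^l)\rangle\le A\,e^{-\theta s(t-1)}\;\EE\big[(t+\xi+\eta)^n\,e^{\theta\xi}\,e^{\theta cs\eta}\big].\]
The variables $\xi$ and $\eta$ are independent, and $\theta<1$ and $\theta cs<k/2\rho$. Since these inequalities are strict, the powers of $\xi$ and $\eta$ can be absorbed into the exponentials. Lemma \ref{tails} then gives
\begin{equation}\label{small}
\langle b(E_m\otimes L^l)\rangle\le A_\theta\,(1+t)^n\,e^{-\theta st},
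\end{equation}
with $A_\theta$ independent of $t$ and $l$.

Apply $\langle\,\cdot\,\rangle$ to the first inequality in \eqref{leray}, and let $l\to\infty$. By Propositions \ref{RR} and \ref{localterm}, the upper limit in the theorem is at most the right side of \eqref{small}. Here $s<\delta(R)$ and $\theta<1$ were arbitrary. Given $s_0<\delta(R)$, choose them so that $\theta s>s_0$. This yields the bound $Ae^{-s_0t}$.
\end{proof}

\subsection{Relating the local terms to Gromov-Witten theory}

\begin{proof}[Proof of Corollary \ref{GW}]
A nonconstant genus-zero stable map of degree at most $s$ has connected image, and the components of the image are rational curves of degree less than $\delta(R)$. So it maps into a single $R_\nu$, and its contribution can be computed on $Y$.

Let $h$ be the hyperplane class of $R_\nu=\P^{N-1}$. The codimension of $R_\nu$ is $r\ge2$. In this case the mirror theorem for concave bundles \cite{Gi2} \cite{LLY} has trivial mirror map, and it states that
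\[\ev_*\frac{[\M_{0,1}(Y,p)]^{\vir}}{z(z-\psi)}=\frac{\prod_{i=1}^r\prod_{j=1}^{d_ip-1}(-d_ih-jz)}{\prod_{j=1}^p(h+jz)^N}\]
in the cohomology of $\P^{N-1}$, for every degree $p\ge1$. The Gamma class of $X$ restricts to $\Gamma(1+h)^N\prod_i\Gamma(1-d_ih)$. Setting $z=-1$, we find that the maps of degree $p$ to $R_\nu$ contribute
\[\operatorname*{Res}_{h=0}\;e^{et(h-p)}\,\frac{\Gamma(1+h)^N}{h^N\prod_{j=1}^p(h-j)^N}\prod_{i=1}^r\Big(\Gamma(1-d_ih)\prod_{j=1}^{d_ip-1}(j-d_ih)\Big)\]
to $Z_s(t)$, provided that $ep\le s$. By the functional equation of $\Gamma$, this is the residue at $w=-p$ of the integrand in \eqref{Phi}, with $u=et$.

That integrand decays exponentially in vertical strips. Move the contour to $\operatorname{Re}w=-w_0$, where $s/e<w_0<\lfloor s/e\rfloor+1$. Then $\Phi_\nu(et)$ equals the sum of the residues with $ep\le s$, up to $O(e^{-st})$. So \eqref{corr} follows from Theorem \ref{main}.

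Under the hypothesis on the threefold, the rational curves of degree at most $D$ are isolated, and hence finite in number. By Section \ref{interest}, they form an exceptional system with $\delta(R)\ge D+1$. Taking $s>D$ in \eqref{corr} determines the coefficient of each $(2+dt)e^{-dt}$ with $d\le D$.
\end{proof}

\begin{remark}
For a threefold as in the corollary, the Leray sequence and \eqref{small} also locate the corrections. Up to the same error, $\langle h^1(E_m\otimes L^l)\rangle$ is the instanton sum $\sum_{d\le s}N_d(2+dt)e^{-dt}$, while $h^2$ and $h^3$ are negligible.
\end{remark}

\begin{remark}\label{divisor}
When $R_\nu$ is a divisor, the residues of \eqref{Phi} are the terms of the $I$-function of $Y$, whose mirror map is not trivial. For example, a $(-2)$-curve on a K3 surface has $\Phi_\nu(u)\sim ue^{-u}$, although the Gromov-Witten invariants of positive degree vanish. If this curve is the only rational curve of least degree, then Theorem \ref{main} shows that \eqref{corr} fails. So the hypothesis on the codimension cannot be dropped.
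\end{remark}

\section*{Appendix: Explicit formulas}

For a curve with normal bundle $\O(-1)^{\oplus2}$, the integrand in \eqref{Phi} is $\pi^2e^{uw}/(w\sin\pi w)^2$. Summing the residues gives
\[\Phi(u)=2\Li_3(e^{-u})+u\Li_2(e^{-u})=\sum_{p\ge1}\frac{(2+pu)\,e^{-pu}}{p^3},\qquad u>0.\]
The factor $p^{-3}$ is the multiple cover contribution of Aspinwall and Morrison \cite{AM}. In Proposition \ref{localterm} it was obtained by counting monomials.

We combine this with Section \ref{interest} and the numbers of lines computed in \cite{LT}. For a general member of each family, with $L=\O(1)$, the function $V_l(t)$ is approximated in the sense of Theorem \ref{main} by
\begin{align*}
X_{3,3}:&\quad\tfrac32t^3-54\,\zeta(2)\,t+144\,\zeta(3)+1053\,(t+2)e^{-t}&&(s<2),\\
X_{2,2,2,2}:&\quad\tfrac83t^3-64\,\zeta(2)\,t+128\,\zeta(3)+512\,(t+2)e^{-t}&&(s<2),\\
X_5:&\quad\tfrac56t^3-50\,\zeta(2)\,t+200\,\zeta(3)+\textstyle\sum_{d=1}^4n_d\,\Phi(dt)&&(s<5).
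\end{align*}
Here $n_1,\dots,n_4$ are the numbers $2875$, $609250$, $317206375$ and $242467530000$ of rational curves on the quintic.

\end{document}
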